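\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\KHI}{\mathit{KHI}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\Inat}{I^{\natural}}
\newcommand{\Ish}{I^{\sharp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{testing}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}

\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\begin{document}

\title{Cosmetic crossings and the genus of the smoothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the genus of the oriented smoothing of a crossing is an obstruction to the crossing being cosmetic, with no hypothesis on the knot. If two of the knots obtained by twisting at a crossing are isotopic, then all of these knots and the smoothing have the same genus. The main step is that the crossing change maps of instanton knot homology are nilpotent around any closed sequence of positive-to-negative crossing changes. As an application, we prove the generalized nugatory crossing conjecture for every band on a two-component link, split or not, that cannot be made to miss a Seifert surface of maximal Euler characteristic.
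\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

It is still not known which crossing changes preserve the isotopy class of a knot. Let $K\subset S^3$ be an oriented knot, and let $D$ be a disc whose interior meets $K$ in two points of opposite sign. The curve $L=\partial D$ is called a crossing circle. Surgery on $L$ with coefficient $-1/n$ puts $n$ full twists in the two strands and turns $K=K_0$ into a knot $K_n$. For $n=\pm1$ this is an ordinary crossing change. If $L$ bounds a disc that misses $K$, the crossing is nugatory, and every $K_n$ is isotopic to $K$. Any other crossing for which some $K_n$ with $n\neq0$ is isotopic to $K$ is called cosmetic. The nugatory crossing conjecture of Lin \cite[Problem 1.58]{Kirby}, in its generalized form, predicts that cosmetic crossings do not exist.

Most results on the conjecture restrict the knot. It holds for the unknot \cite{Gabai2, ST}, for 2-bridge knots \cite{Torisu} and for fibered knots \cite{Kalf}. Balm and Kalfagianni \cite{BK} found obstructions for genus one knots. These were developed in \cite{BFKP}, and Ito \cite{Ito} then settled ordinary crossing changes on genus one knots with non-trivial Alexander polynomial. Following work of Lidman and Moore \cite{LM}, Lee \cite{Lee} has proved the conjecture for knots whose branched double cover is an L-space, and so for alternating knots. Wang \cite{Wang} restricts instead the two-component link $J$ obtained by smoothing the crossing. He observes that the conjecture holds when $\Delta_J\neq0$, and proves it when $J$ is split. For an asymptotic result about large twists see \cite{KLMWZ}.

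In this paper we restrict neither the knot nor the link, and compare their genera. Let $\chi(J)$ be the largest Euler characteristic of a Seifert surface for $J$, and put $g(J)=1-\frac12\chi(J)$. By work of Gabai \cite{Gabai2} and of Scharlemann and Thompson \cite{ST}, the numbers $g(J)$ and $g(K_n)$, $n\in\ZZ$, are all equal with at most one exception. The usual first step in studying a cosmetic crossing, as in \cite{BK}, is to note that the exception cannot be one of the two isotopic knots. We prove that there can be no exception at all.

\begin{named}{Theorem \ref{thm:main}}
Let $\{K_n\}$ be the twist family at a crossing of an oriented knot, and let $J$ be the smoothing. If $K_a$ is isotopic to $K_b$ for some $a\neq b$, then $g(K_n)=g(J)$ for every $n\in\ZZ$.
\end{named}

The hard case is $g(J)<g(K)$. The knots $K_n$ then have the same genus and isomorphic knot Floer groups in the top Alexander grading. When $\Delta_J=0$ they also have the same Alexander polynomial. We settle this case by a more general statement, in which the crossing may vary from one step to the next.

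\begin{named}{Theorem \ref{thm:cycle}}
Let $K^0,K^1,\dots,K^m=K^0$, with $m\geq1$, be oriented knots such that $K^{i+1}$ is obtained from $K^i$, up to isotopy, by changing a positive crossing to a negative one. Let $J^i$ be the smoothing of that crossing. Then
$$\max_i g(J^i)\ \geq\ \max_i g(K^i).$$
\end{named}

The proof looks at one map in two ways. In instanton knot homology, a crossing change induces a map that is an isomorphism in Alexander gradings above $g(J)$. We show that in singular instanton homology the same map is a linear combination of maps induced by non-orientable surfaces of self-intersection $4$. It therefore strictly raises the filtration that Kronheimer and Mrowka \cite{KMfilt} derived from Khovanov homology. Around a closed sequence the composite is nilpotent, so it cannot be an isomorphism on a non-zero summand.

The closest earlier work is that of Wang \cite{Wang}, which extends a theorem of Hedden and Watson \cite{HW}. For split $J$, he shows that each twist shifts a summand of Khovanov homology by two homological degrees. Our filtration shift is the same phenomenon. His summand comes from a ribbon concordance that is particular to split links, while ours comes from the Alexander grading. His theorem also covers split links with $g(J)=g(K)$, which ours does not. Daemi, Lidman and Miller Eismeier \cite{DLM} obstructed cosmetic surgeries by setting an isomorphism against a filtration that it shifts, in their case the Chern--Simons filtration. Crossing change maps are described through the homology of the Hopf link in \cite{ISST}.

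As applications, we show that twisting a minimal genus Seifert surface along an arc gives pairwise distinct knots whenever the surface cut along that arc is not minimal (Corollary \ref{cor:arcs}). For every two-component link, we reduce the conjecture to the bands that miss one of its minimal Seifert surfaces (Corollary \ref{cor:bands}). We do not prove the full conjecture. What remains is the case in which $J$ is not split, $\Delta_J=0$, and all the genera above agree.

We work in the smooth category, and isotopies of knots preserve orientations. Instanton homology is taken with complex coefficients.

\section{Twist families and Seifert surfaces}\label{sec:surfaces}

In this section we fix notation and construct the Seifert surfaces that will be needed later.

Let $D$ be a crossing disc for $K$, let $L=\partial D$, and let $\alpha\subset D$ be an arc joining the two points of $D\cap K$. Choose a neighborhood $D\times[-1,1]$ of $D$ that meets $K$ in $\partial\alpha\times[-1,1]$.

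\begin{define}
The \emph{twist family} of $L$ consists of the knots $K_n$, $n\in\ZZ$, obtained from $K$ by $(-1/n)$-surgery on $L$. The \emph{smoothing} $J$ is the oriented two-component link obtained from $K$ by replacing $\partial\alpha\times[-1,1]$ with $\alpha\times\{\pm1\}$. A Seifert surface for $J$ may be disconnected but has no closed components. It is \emph{minimal} if it has the largest possible Euler characteristic, which we denote by $\chi(J)$. We set $g(J)=1-\frac12\chi(J)$.
\end{define}

For every $n$, the knot $K_{n+1}$ is obtained from $K_n$ by changing a positive crossing to a negative one, and the smoothing of that crossing is $J$. Conversely, every change of a positive crossing has the form $K_0\to K_1$ for some crossing circle. The next proposition is a standard consequence of Gabai's work; compare \cite[Section 2]{BK}.

\begin{prop}\label{prop:gabai}
There is a Seifert surface $S$ for $K$ that is disjoint from $L$, meets $D$ in the single arc $\alpha$, and has the following properties.
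\begin{enumerate}
\item $g(J)\leq g(S)$, and $g(K_n)\leq g(S)$ for all $n$.
\item $g(K_n)=g(S)$ for all but at most one $n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S$ have least genus among the Seifert surfaces for $K$ that miss $L$. Then $S\cap D$ consists of circles and one arc, which we may take to be $\alpha$. Circles that do not enclose $\alpha$ can be removed by surgery on $S$, starting with an innermost one and discarding closed components. This does not raise the genus. Circles that enclose $\alpha$ can be removed by shrinking $D$, which is an isotopy of $L$ in the complement of $K$.

Twisting $S$ along $\alpha$ gives a Seifert surface for $K_n$ of the same genus. Cutting $S$ along $\alpha$ gives a Seifert surface for $J$ of Euler characteristic $2-2g(S)$. This proves (1).

If $K\cup L$ is split, then every $K_n$ is isotopic to $K$ and $g(S)=g(K)$. Otherwise the exterior of $K\cup L$ is irreducible and $S$ is norm minimizing in it. By \cite[Corollary 2.4]{Gabai2}, $S$ remains norm minimizing in all but at most one Dehn filling along $L$. This proves (2).
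\end{proof}

Surgery on $L$ with coefficient $0$ turns $K$ into a null-homologous knot in $S^1\times S^2$, which we call $K_\infty$.

\begin{lemma}\label{lem:knotify}
The knot $K_\infty$ has a Seifert surface of genus $g(J)$.
\end{lemma}

\begin{proof}
The disc $D$ and a meridian disc of the surgery solid torus form a sphere that meets $K_\infty$ twice. Cut along this sphere and cap off with two balls, each containing an unknotted arc. The result is $(S^3,J)$. Thus $(S^1\times S^2,K_\infty)$ is obtained from $(S^3,J)$ by removing a small ball centered on each component of $J$ and gluing the two boundary spheres.

A minimal Seifert surface for $J$ meets each ball in a half-disc, and so meets each sphere in an arc joining the two points of $J$. Any two such arcs on a sphere are isotopic, so we may match them. We obtain a connected oriented surface with boundary $K_\infty$ and Euler characteristic $\chi(J)-1=1-2g(J)$.
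\end{proof}

\section{The crossing change map}\label{sec:map}

Here we define the map associated to a crossing change and show that it is an isomorphism in Alexander gradings above $g(J)$. We follow the conventions of \cite[Section 2]{KMalex}.

Let $K$ be a knot with a Seifert surface $S$ in a closed oriented 3-manifold, and let $F$ be a torus with one boundary component. Form a closed manifold $Z(K)$ by gluing $F\times S^1$ to the exterior of $K$, with $\partial F$ glued to $\partial S$ and $S^1$ glued to the meridian. Let $w$ be the line bundle dual to a non-separating curve in $F$, and write $I(K)$ for the instanton homology $I_*(Z(K))_w$. This is a finite-dimensional vector space with a relative $\ZZ/8$-grading.

A point $y$ and the classes $\sigma\in H_2(Z(K))$ give commuting operators $\mu(y)$ and $\mu(\sigma)$ on $I(K)$. A cobordism map commutes with $\mu(y)$, and it intertwines the operators of classes that are homologous in the cobordism. Put $\bar S=S\cup F$. The group $\KHI(K,j)\subset I(K)$ is the simultaneous generalized eigenspace of $(\mu(y),\mu(\bar S))$ for the eigenvalues $(2,2j)$. For knots in $S^3$ it does not depend on $S$. We use two results of Kronheimer and Mrowka.
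\begin{enumerate}
\item[(I1)] If $(2,2j)$ is a simultaneous eigenvalue of $(\mu(y),\mu(\sigma))$, then $|2j|$ is at most the Thurston norm of $\sigma$. See \cite[Proposition 7.5]{KMsut} and \cite[Section 2.1]{KMalex}.
\item[(I2)] If $K\subset S^3$, then $\KHI(K,g(K))\neq0$. See \cite[Proposition 7.16]{KMsut}.
\end{enumerate}

Now let $L$ be a crossing circle for $K=K_0\subset S^3$. Attaching a 2-handle along $L$ with framing $-1$ gives a cobordism from $Z(K_0)$ to $Z(K_1)$. The circle $L$ bounds a once-punctured torus $P$ in the exterior of $K$, obtained by tubing $D$ along an arc of $K$. Let $E$ be the closed torus formed by $P$ and the core of the handle. Equip the cobordism with the bundle obtained from the pull-back of $w$ by adding the Poincar\'e dual of $E$. We call the induced map
$$A\colon I(K_0)\longrightarrow I(K_1)$$
the \emph{crossing change map}.

This map is part of Floer's exact triangle \cite{BD}, \cite[Theorem 2.1]{Scaduto}:
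\begin{equation}\label{eq:floer}
\cdots\longrightarrow I(K_0)\stackrel{A}{\longrightarrow} I(K_1)\longrightarrow I(K_\infty)\longrightarrow I(K_0)\longrightarrow\cdots.
\end{equation}
Since the choice of bundle will matter in Section \ref{sec:nilpotent}, let us explain it. In Floer's triangle the bundle on one of the three manifolds is modified along the core of the filling torus, and we are free to choose which one. We modify it along $L\subset Z(K_0)$. The bundle on the first cobordism is then modified along the core of the handle. The surface $P$ identifies the modified bundle on $Z(K_0)$ with $w$, and this accounts for the class $E$.

\begin{prop}\label{prop:iso}
For $j>g(J)$, the map $A$ restricts to an isomorphism from $\KHI(K_0,j)$ to $\KHI(K_1,j)$.
\end{prop}

\begin{proof}
Take $S$ disjoint from $L$. Then $\bar S$ lies in all three manifolds of \eqref{eq:floer}, and the three maps commute with $\mu(y)$ and $\mu(\bar S)$. So it is enough to show that $(2,2j)$ is not a simultaneous eigenvalue on $I(K_\infty)$.

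Let $S_\infty$ be the surface of Lemma \ref{lem:knotify}. The second homology of the exterior of $K_\infty$ is generated by the torus $T$ obtained by capping off $P$ in the surgery solid torus. Hence
$$[\bar S]=[S_\infty\cup F]+k[T]\in H_2(Z(K_\infty))$$
for some integer $k$. The surface $S_\infty\cup F$ has genus $g(J)+1$, and $[T]$ has norm zero. Therefore $[\bar S]$ has norm at most $2g(J)<2j$, and (I1) applies.
\end{proof}

\section{Obstructing closed sequences of crossing changes}\label{sec:nilpotent}

In this section we show that crossing change maps are nilpotent around a closed sequence, and we deduce Theorem \ref{thm:cycle}.

\subsection{Singular instanton homology}
Kronheimer and Mrowka \cite{KMunknot} associate a vector space $\Ish(H)$ to a link $H\subset S^3$, and a vector space $\Inat(K)$ to a link $K$ with a marked point. The first is defined by adding an auxiliary Hopf link to $H$. The second is defined by adding a meridian, the \emph{earring}, at the marked point. All our knots will agree near a fixed marked point. Crossing discs will avoid this point, and isotopies and cobordisms will be products near it.

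Let $(W,\Sigma)$ be a cobordism of pairs, where $\Sigma$ need not be orientable. Let $\omega\subset W$ be a closed surface transverse to $\Sigma$, along which the bundle is modified. These data induce a map, which is defined up to sign and depends on $\omega$ only through its mod 2 homology class \cite[Section 4]{KMunknot}. Signs will play no role. We have $\Ish(\emptyset)=\CC$, so a triple $(X,\Sigma,\omega)$ with $\partial(X,\Sigma)=(S^3,H)$ determines an element of $\Ish(H)$.

For a cobordism $\Sigma\subset[0,1]\times S^3$ between knots, with $\omega$ empty, we write the map as $\Inat(\Sigma)$. The self-intersection $\Sigma\cdot\Sigma$ is measured against the Seifert framings at the ends. We need the following results.

\begin{enumerate}
\item[(S1)] For a knot $K$, the space $\Inat(K)$ is isomorphic to the quotient of $I(K)$ by an involution of degree $4$. The isomorphism is induced by an excision cobordism, which is a product outside a tubular neighborhood of $K$ that contains the earring \cite[Section 5, proof of Proposition 1.4]{KMunknot}.

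\item[(S2)] For a split union there is an isomorphism $\Inat(K)\otimes\Ish(H)\cong\Inat(K\sqcup H)$ that is natural for split cobordisms. This is the excision theorem \cite[Theorem 5.6]{KMunknot}, applied to a torus around the earring and a torus around one component of the auxiliary Hopf link. Naturality holds because the excision cobordism is a product away from these tori.

\item[(S3)] A link and its two resolutions at a crossing, in the appropriate cyclic order, fit into an exact triangle of groups $\Ish$. The maps are induced by the three band moves. The composite of two consecutive band moves is the connected sum of the reverse of the third with a standard $\mathbb{RP}^2\subset S^4$ of self-intersection $+2$ \cite[Sections 6 and 7]{KMunknot}.

\item[(S4)] The group $\Ish$ of the unknot has dimension two, and the maps for discs and pairs of pants agree with those of Khovanov homology \cite[Section 8]{KMunknot}. Hence this group is spanned by the elements determined by a standard disc and a standard once-punctured torus in $B^4$.

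\item[(S5)] A diagram of $K$ gives a finite-dimensional complex that computes $\Inat(K)$ and is filtered by Khovanov's homological degree. For any cobordism $\Sigma\subset[0,1]\times S^3$, the map $\Inat(\Sigma)$ is induced by a chain map that raises this filtration by at least $\frac12\Sigma\cdot\Sigma$. This is \cite[Proposition 1.5]{KMfilt}, in the reduced form given in the remark that follows it.
\end{enumerate}

We will use (S5) only through the following consequence. For a fixed knot $K$ there is a constant $C$ such that
\begin{equation}\label{eq:vanish}
\Inat(\Sigma)=0\quad\text{for every cobordism $\Sigma$ from $K$ to $K$ with }\Sigma\cdot\Sigma>C.
\end{equation}

\subsection{A computation for the Hopf link}
Let $N$ be the disc bundle over $S^2$ with Euler number $-1$. Let $\Sigma_N$ be the union of two fibers, and let $\omega_N$ be the zero section. Then $\partial N=S^3$, and $H=\partial\Sigma_N$ is a Hopf link. Let $z\in\Ish(H)$ be the element determined by $(N,\Sigma_N,\omega_N)$.

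The unoriented link $H$ bounds two Hopf bands $Q_+$ and $Q_-$ in $S^3$. We label them so that the boundary orientation of $Q_\pm$ gives linking number $\pm1$. We use the same names for their push-ins into $B^4$.

For a surface bounded by $H$, let $e$ denote its normal Euler number relative to the zero framings of the two components of $H$. The band $Q_\pm$ frames each component by $\mp1$. Nearby fibers of $N$ frame each component by $+1$. These framings extend over the respective surfaces, so
\begin{equation}\label{eq:euler}
e(Q_\pm)=\pm2,\qquad e(\Sigma_N)=-2.
\end{equation}
Let $Q_+'\subset B^4$ be $Q_+$ with a trivial orientable handle added. Then $e(Q'_+)=2$ as well.

\begin{lemma}\label{lem:hopf}
The element $z$ is a linear combination of the elements of $\Ish(H)$ determined by $Q_+$ and $Q_+'$.
\end{lemma}

\begin{proof}
Apply (S3) at a crossing of the two-crossing diagram of $H$. Both resolutions are unknots, so we get an exact sequence
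$$\Ish(U)\stackrel{a}{\longrightarrow}\Ish(H)\stackrel{b}{\longrightarrow}\Ish(U).$$
The checkerboard surfaces of this diagram are $Q_+$ and $Q_-$. Thus, for some sign $\epsilon$, the band move $a$ completes a disc to $Q_\epsilon$, and the band move $b$ cuts $Q_{-\epsilon}$ along a cocore.

We first determine $\epsilon$. By \eqref{eq:euler}, the composite of $a$ and $b$ has self-intersection $e(Q_\epsilon)-e(Q_{-\epsilon})=4\epsilon$. The third band move of the triangle goes from an unknot to an unknot. It caps off to a projective plane in $S^4$, so it has self-intersection $\pm2$. By (S3) we get $4\epsilon=2\pm2$, and hence $\epsilon=1$.

Next we show that $b(z)=0$. View $N$ as $D^2\times D^2$ with a $(-1)$-framed 2-handle attached along $c=\partial D^2\times\{0\}$. Then $\Sigma_N=\partial I\times D^2$, for an arc $I$ in the interior of the first factor. The annulus $Q=I\times\partial D^2$ is disjoint from $c$, and after the surgery it is a Hopf band bounded by $H$. It orients the two fibers oppositely, so $Q=Q_-$.

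The band move $b$ cuts $Q$ along a cocore, and we may perform it before attaching the handle. The resulting unknot bounds a disc, namely $Q$ cut open, that misses $c$. So $c$ is split from this unknot. It follows that the cobordism defining $b(z)$ is obtained from a surface in $B^4$ by blowing up a point not on the surface. The class of $\omega_N$ is that of the exceptional sphere.

Move the blow-up to the start of the cobordism. Then $b(z)$ factors through the map $\Ish(\emptyset)\to\Ish(\emptyset)$ induced by $([0,1]\times S^3)\,\#\,\overline{\mathbb{CP}}{}^2$, with $\omega$ the exceptional sphere. Since $\omega\cdot\omega=-1$, all moduli spaces on this cobordism have dimension $2$ mod $4$. The map is therefore zero, and $b(z)=0$.

By exactness, $z=a(u)$ for some $u\in\Ish(U)$. By (S4), $u$ is a combination of the elements determined by a disc and a once-punctured torus. The band move $a$ completes these surfaces to $Q_+$ and $Q_+'$.
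\end{proof}

\subsection{Nilpotence}
Let $L$ be a crossing circle for $K=K_0$. Let $W$ be obtained from $[0,1]\times S^3$ by attaching a $(-1)$-framed 2-handle along $L$. The annulus $\Sigma_W=[0,1]\times K$ is a cobordism in $W$ from $K_0$ to $K_1$. It has self-intersection zero, because $K$ and $L$ have linking number zero.

Form the torus $E\subset W$ as in Section \ref{sec:map}, tubing along the arc of $K$ that avoids the marked point. Let
$$A^\natural\colon\Inat(K_0)\longrightarrow\Inat(K_1)$$
be the map induced by $(W,\Sigma_W,E)$. The handle and $E$ lie in the region where the excision cobordism of (S1) is a product. Hence $A^\natural$ is the map that $A$ induces on the quotients in (S1).

\begin{lemma}\label{lem:four}
There are cobordisms $\Sigma,\Sigma'\subset[0,1]\times S^3$ from $K_0$ to $K_1$, with $\Sigma\cdot\Sigma=\Sigma'\cdot\Sigma'=4$, such that $A^\natural$ is a linear combination of $\Inat(\Sigma)$ and $\Inat(\Sigma')$.
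\end{lemma}

\begin{proof}
The disc $D$ and the core of the handle form a sphere $E'\subset W$ of self-intersection $-1$. It is homologous to $E$ and meets $\Sigma_W$ transversely in two points. We may use $E'$ in place of $E$ to define $A^\natural$. A tubular neighborhood of $E'$ is then a copy of the triple $(N,\Sigma_N,\omega_N)$. Replacing $N$ by $B^4$ turns $W$ into $[0,1]\times S^3$, with $K_0$ and $K_1$ at the ends.

Consider any triple $(X,\Sigma_X,\omega_X)$ with boundary $(S^3,H)$, and let $x\in\Ish(H)$ be the element that it determines. Glue it into $W$ in place of $N$. Choose an arc, disjoint from $\Sigma_W$, from the incoming end of $W$ to $\partial N$, and slide $X$ down along this arc. This writes the glued cobordism as a split cobordism from $K_0$ to $K_0\sqcup H$, followed by a cobordism $B$ from $K_0\sqcup H$ to $K_1$ that does not depend on the triple. By (S2), the glued cobordism induces the map
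$$v\longmapsto \Inat(B)(v\otimes x),$$
which is linear in $x$.

For $x=z$ this map is $A^\natural$. Let $\Sigma$ and $\Sigma'$ be the surfaces obtained by gluing in $(B^4,Q_+)$ and $(B^4,Q'_+)$. By Lemma \ref{lem:hopf}, $A^\natural$ is a combination of $\Inat(\Sigma)$ and $\Inat(\Sigma')$. Finally, \eqref{eq:euler} gives
$$\Sigma\cdot\Sigma=\Sigma_W\cdot\Sigma_W-e(\Sigma_N)+e(Q_+)=0+2+2=4,$$
and the same holds for $\Sigma'$.
\end{proof}

Now let $K^0,\dots,K^m=K^0$ be a closed sequence of crossing changes, as in the introduction. Let $A_i$ be the crossing change map of the $i$th step. Let $f_i$ be the end of an ambient isotopy that carries the changed knot to $K^{i+1}$. We may assume that $f_i$ is the identity near the marked point and matches the Seifert-framed tubular neighborhoods of the two knots. Then $f_i$ extends by the identity over $F\times S^1$, preserves the class of $\bar S$, and commutes with the excision in (S1). Set
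$$\Theta=(f_{m-1})_*A_{m-1}\cdots(f_0)_*A_0\colon\ I(K^0)\longrightarrow I(K^0).$$

\begin{prop}\label{prop:nilpotent}
The map $\Theta$ is nilpotent.
\end{prop}

\begin{proof}
Let $\Theta^\natural$ be the induced map on $\Inat(K^0)$. On $\Inat$, each $(f_i)_*$ is induced by the trace of an isotopy, which has self-intersection zero. By Lemma \ref{lem:four}, the power $(\Theta^\natural)^k$ is a linear combination of maps $\Inat(\Sigma)$, where each $\Sigma$ is a cobordism from $K^0$ to itself with $\Sigma\cdot\Sigma=4km$. By \eqref{eq:vanish}, $(\Theta^\natural)^k=0$ for large $k$.

The involution in (S1) has degree $4$, so each of the eight graded pieces of $I(K^0)$ injects into the quotient $\Inat(K^0)$. The map $\Theta^k$ is homogeneous and induces zero on that quotient. Hence $\Theta^k=0$.
\end{proof}

\begin{theorem}\label{thm:cycle}
Let $K^0,K^1,\dots,K^m=K^0$, with $m\geq1$, be oriented knots such that $K^{i+1}$ is obtained from $K^i$, up to isotopy, by changing a positive crossing to a negative one. Let $J^i$ be the smoothing of that crossing. Then
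$$\max_i g(J^i)\ \geq\ \max_i g(K^i).$$
\end{theorem}

\begin{proof}
Relabel cyclically so that $g=g(K^0)$ is the largest of the genera $g(K^i)$. Suppose that $g(J^i)<g$ for every $i$. By Proposition \ref{prop:iso}, each $(f_i)_*A_i$ maps $\KHI(K^i,g)$ isomorphically onto $\KHI(K^{i+1},g)$. So $\Theta$ restricts to an automorphism of $\KHI(K^0,g)$, which is non-zero by (I2). This contradicts Proposition \ref{prop:nilpotent}.
\end{proof}

\section{Further obstructions: twist families of non-constant genus}\label{sec:twist}

It remains to treat the case in which the exceptional genus belongs to one of the knots $K_n$. Here most of the work is done by the following theorem of Ni \cite{Ni}.

\smallskip
\emph{Let $L$ be a null-homologous knot in a closed oriented 3-manifold $Y$ with $b_1(Y)>0$. Suppose that every non-zero class in $H_2(Y)\cong H_2(Y\smallsetminus L)$ has strictly smaller Thurston norm in $Y$ than in $Y\smallsetminus L$. If the surgeries on $L$ with coefficients $r,s\in\mathbb{Q}$ are homeomorphic, then $r=\pm s$.}
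\smallskip

\begin{prop}\label{prop:nonconstant}
If the knots $K_n$ of a twist family do not all have the same genus, then no two of them are isotopic.
\end{prop}

\begin{proof}
By Proposition \ref{prop:gabai}, we may reindex so that $g(K_n)=g$ for all $n\neq0$ and $g(K_0)<g$. Suppose that $K_a$ is isotopic to $K_b$ with $a>b$. Then $a$ and $b$ are non-zero.

Add a trefoil summand $R$ to each $K_n$, away from $D$, and let $Y_n$ be the result of 0-surgery on $K_n\#R$. Then $L$ is null-homologous in $Y_0$, and $(-1/n)$-surgery on it gives $Y_n$. By \cite{Gabai3}, a generator of $H_2(Y_n)\cong\ZZ$ has norm $2g(K_n)$. So the generator has norm $2g(K_0)$ in $Y_0$. In $Y_0\smallsetminus L$ its norm is at least its norm in $Y_a$, which is $2g$. Since $Y_a\cong Y_b$, Ni's theorem gives $b=-a$.

We exclude this case with the Maslov grading of knot Floer homology. Write $V^n_m=\HFK_m(K_n,g)$. The skein sequence \cite[Theorem 1.1]{OSskein} has the form
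$$\cdots\longrightarrow C_{m+1}\longrightarrow V^n_m\longrightarrow V^{n+1}_m\longrightarrow C_m\longrightarrow V^n_{m-1}\longrightarrow\cdots,$$
where $C$ is $\HFK(J,g)$ with a grading shift that does not depend on $n$. Knot Floer homology detects the genus \cite{OSgenus}, so $V^0=0$ and $V^1\neq0$. Hence $V^1_m\cong C_m$ for all $m$, and $C\neq0$.

Let $m$ be the largest degree in which $C$ is non-zero. Then $V^n_m\to V^{n+1}_m$ is injective for every $n$. Therefore $V^{-a}_m$ injects into $V^0_m=0$, while $V^a_m$ contains $V^1_m\neq0$. Thus $K_a$ and $K_{-a}$ are not isotopic.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\{K_n\}$ be the twist family at a crossing of an oriented knot, and let $J$ be the smoothing. If $K_a$ is isotopic to $K_b$ for some $a\neq b$, then $g(K_n)=g(J)$ for every $n\in\ZZ$.
\end{theorem}

\begin{proof}
Let $S$ be the surface of Proposition \ref{prop:gabai}, so that $g(J)\leq g(S)$. By Proposition \ref{prop:nonconstant}, the knots $K_n$ all have the same genus, and it must be $g(S)$. Assume that $a<b$. Then $K_a,K_{a+1},\dots,K_b$ is a closed sequence of positive-to-negative crossing changes, and each of them has smoothing $J$. Theorem \ref{thm:cycle} gives $g(J)\geq g(S)$.
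\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Arcs on Seifert surfaces}
A properly embedded arc $\alpha$ in a Seifert surface $S$ determines a crossing disc that meets $S$ in $\alpha$. Write $S_\alpha$ for the surface obtained by cutting $S$ along $\alpha$. Its boundary is the smoothing.

\begin{corollary}\label{cor:arcs}
Let $S$ be a minimal genus Seifert surface of a knot, and let $\alpha\subset S$ be a properly embedded arc. Suppose that $S_\alpha$ is not minimal, as happens for instance when it is compressible. Then the knots obtained by twisting $S$ along $\alpha$ are pairwise non-isotopic.
\end{corollary}

\begin{proof}
We have $\chi(J)>\chi(S_\alpha)=2-2g(S)$, so $g(J)<g(S)=g(K_0)$. Apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Murasugi sums with pretzel surfaces}
Let $p\geq3$ and $r$ be odd, and let $P_r$ be the standard genus one surface of the pretzel knot $P(p,-p,r)$. It has minimal genus, since the knot has determinant $p^2$.

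\begin{corollary}\label{cor:murasugi}
Let $G$ be a minimal Seifert surface of any link. Form a Murasugi sum $S_r$ of $G$ and $P_r$, along a fixed polygon that misses the third band of $P_r$, such that $\partial S_r$ is a knot. Then the knots $\partial S_r$, for $r$ odd, are pairwise non-isotopic.
\end{corollary}

\begin{proof}
A Murasugi sum of minimal surfaces is minimal \cite{Gabai1}, so $S_r$ has minimal genus. Let $\alpha$ be a cocore of the third band. A full twist along $\alpha$ changes $r$ by $2$. Cutting $P_r$ along $\alpha$ leaves an unknotted, untwisted annulus, which has a compressing disc on each side. The disc on the side opposite to $G$ can be chosen to miss $G$, and then it compresses $(S_r)_\alpha$. Apply Corollary \ref{cor:arcs}.
\end{proof}

\subsection{Bands on a fixed link}
Following \cite{Wang}, we may instead fix an oriented two-component link $J$ and a band joining its components, compatible with the orientation. Adding full twists to the band produces a twist family with smoothing $J$, and every twist family arises in this way.

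\begin{corollary}\label{cor:bands}
If two knots of the twist family of a band on $J$ are isotopic, then $J$ has a minimal Seifert surface that meets the band only along its two ends. In particular, the knots of the family are pairwise non-isotopic if the Alexander polynomial of one of them has span greater than $2g(J)$.
\end{corollary}

\begin{proof}
Suppose that two of the knots are isotopic, and let $S$ be the surface of Proposition \ref{prop:gabai}. By Theorem \ref{thm:main}, $g(J)=g(S)$. So $S_\alpha$ is a minimal Seifert surface for $J$, and the band is a neighborhood of $\alpha$ in $S$. For the second statement, recall that the span of the Alexander polynomial of a knot is at most twice its genus.
\end{proof}

The two criteria of \cite{Wang} leave open the non-split links with $\Delta_J=0$. Corollary \ref{cor:bands} applies to infinitely many bands on each such link, as the following construction shows.

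Choose any band on $J$, let $K'$ be the resulting knot, and let $B$ be a ball neighborhood of the band. Let $R_k$ be the connected sum of the torus knot $T(2,2k+1)$ and its mirror image. It is obtained from the two-component unlink by attaching a single band. We may position the unlink so that it agrees with $J$ inside $B$, so that the original band is a trivial band for it, and so that the band producing $R_k$ lies in $B$. Attach this last band to $J$ instead, and call the resulting knot $K^{(k)}$.

Modulo the Conway skein relation, the tangle $K^{(k)}\cap B=R_k\cap B$ is a combination of the two crossingless tangles. Closing up in the two ways gives polynomials $u$ and $v$ with
$$\nabla_{K^{(k)}}=u\,\nabla_J+v\,\nabla_{K'},\qquad \nabla_{R_k}=u\cdot0+v\cdot1.$$
Since $\nabla_J=0$, we get $\nabla_{K^{(k)}}=\nabla_{R_k}\nabla_{K'}$, which has degree at least $4k$. For $2k>g(J)$, the knots obtained by twisting this band are therefore pairwise non-isotopic, although they all have the same genus and the same Alexander polynomial.

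\end{document}
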